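\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,latexsym}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Corollary}[Lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\pf}{\noindent{\bf Proof.}\ }

\begin{document}

\begin{center}
{\Large\bf Global fluctuations for 1D Riesz gas dynamics}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
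\end{center}

\begin{quote}\footnotesize
We consider $N$ Brownian particles on the line with Riesz repulsion,
$$d\la^i_t=\sqrt{2\theta_N}\,dW^i_t-V'(\la^i_t)\,dt+a_N\sum_{j\ne i}
\frac{\mathrm{sgn}(\la^i_t-\la^j_t)}{|\la^i_t-\la^j_t|^{1+s}}\,dt,$$
for an arbitrary exponent $s>0$. We prove a central limit theorem for linear statistics out of equilibrium. The limit solves the linearized hydrodynamic equation driven by white noise. The initial profile is any probability measure with finite variance, the microscopic arrangement of the particles is arbitrary, and $V$ need not be convex. For $s\le1$ the noise may vanish at any rate. For $s>1$ the temperature is fixed and arbitrary, and we assume that $V''\neq0$ almost everywhere or that the equation of state is differentiable.

The proof uses no loop equation, rigidity estimate or Boltzmann--Gibbs principle. We show that linear statistics are, path by path, differences of semi-convex functions of the driving force. As a result the central limit theorem follows from the law of large numbers and from the differentiability of the hydrodynamic flow.
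\end{quote}

\noindent{\bf Keywords:} Riesz gas, Dyson's Brownian motion, non-equilibrium fluctuations, hydrodynamic limit, fractional porous medium equation, convexity

\smallskip
\noindent{\bf Mathematics Subject Classification (2020):} 60F05; 60H07; 60K35; 82C22; 35R11

\tableofcontents

\section{Introduction and statement of main results}

\subsection{Introduction}

Fix $s>0$ and let $g(x):=|x|^{-s}/s$. The overdamped {\em Riesz gas} is the solution $\la^1_t<\dots<\la^N_t$ of
\begin{equation}\label{SDE}
d\la^i_t=\sqrt{2\theta_N}\,dW^i_t-V'(\la^i_t)\,dt-a_N\sum_{j\ne i}g'(\la^i_t-\la^j_t)\,dt,
\end{equation}
where the $W^i$ are independent Brownian motions. The coupling is chosen so that the energy per particle is of order one:
$$a_N=\frac1N\quad(s<1),\qquad a_N=\frac1{N\log N}\quad(s=1),\qquad a_N=\frac1{N^s}\quad(s>1).$$
The most natural noise level is $\theta_N=a_NN^s/\beta$. Noise and repulsion between neighbours are then comparable, and the gas has inverse temperature $\beta$ on the microscopic scale. Replacing $g$ by $-\log|x|$ and $s$ by $0$, one gets generalized Dyson's Brownian motion.

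\medskip
For the logarithmic interaction, global fluctuations are well understood. Israelsson \cite{Isr} and Bender \cite{Ben} proved that they are Gaussian when $V$ is quadratic. Unterberger \cite{Unt} obtained the result for general convex $V$, and Huang and Landon \cite{HL} reached mesoscopic scales. These proofs start from It\^o's formula for $\sum_if(\la^i_t)$, in which the interaction contributes
\begin{equation}\label{Ito}
a_N\sum_{i<j}\frac{f'(\la^i)-f'(\la^j)}{\la^i-\la^j}\,|\la^i-\la^j|^{-s}.
\end{equation}
For $s=0$ the kernel is smooth, and the equation for the fluctuations closes up to a small quadratic term. For $s>0$ this fails. At fixed $\beta$, neighbouring particles alone contribute to (\ref{Ito}) a term of order $N\theta_N$, which is the {\em square} of the expected size of the fluctuations. This term depends on the microscopic state of the gas, and its fluctuations have to be controlled far from equilibrium.

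\medskip
Here is what is known for $s>0$. Laws of large numbers were proved by Berman and \"Onnheim \cite{BO}, Serfaty \cite{Ser}, and Guillin, Le Bris and Monmarch\'e \cite{GLM} for long-range interactions. For short-range potentials they go back to Varadhan \cite{Var}. Dandekar, Krapivsky and Mallick \cite{DKM} studied dynamical fluctuations of the Riesz gas with the non-rigorous methods of fluctuating hydrodynamics.

Rigorous central limit theorems exist in two other settings. The first is static. Boursier \cite{Bou} treated the Gibbs measure on the circle for $0<s<1$, and Peilen and Serfaty \cite{PS} treated confined gases for small $s$ at mesoscopic scales. The second is the mean-field regime with non-vanishing noise, in which the particles are nearly independent. See Delgadino, Gvalani and Rosenzweig \cite{DGR}, and Wang and Zhao \cite{WZ}.

For short-range interactions, equilibrium fluctuations of interacting Brownian particles are due to Spohn \cite{Spo}. Out of equilibrium, the methods of Chang and Yau \cite{CY} and of Jara and Menezes \cite{JM} concern lattice models with regular profiles, started close to local equilibrium. To our knowledge, no non-equilibrium central limit theorem was available for (\ref{SDE}) at fixed $\beta$, for any $s>0$.

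\medskip
We prove one for every $s>0$. The argument never estimates (\ref{Ito}). By the Clark--Ocone formula, a linear statistic is a stochastic integral whose integrand $\eta^N$ solves the linearized equations of motion backwards in time. It is asymptotically Gaussian as soon as $\eta^N$ has a deterministic limit. This is a form of the Helffer--Sj\"ostrand approach of \cite{NS,GOS,Bou}, where one would go on to homogenize the equation for $\eta^N$. We use instead the fact that the force $r\mapsto r^{-1-s}$ is {\em convex}. This has two consequences:
\begin{itemize}
\item[(i)] the linearized flow preserves the cone of non-decreasing vectors;
\item[(ii)] when $\eta^N$ lies in this cone, the non-linear remainder has a sign.
\end{itemize}
The microscopic derivative $\eta^N$ is therefore trapped between {\em macroscopic} difference quotients, and these are computed by the law of large numbers. It remains to prove that the hydrodynamic equation depends differentiably on the external force. We do so without any assumption on its free boundary.

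Passing derivatives to the limit by convexity is a classical device in equilibrium statistical mechanics. Property (ii) is reminiscent of the GHS inequality \cite{GHS} and of the microscopic concavity of \cite{BKS}. Property (i) is akin to the gap monotonicity of \cite{AH}. We have not seen them combined to derive a dynamical central limit theorem.

\subsection{Notations and basic facts}

We assume throughout that $V\in C^3(\R)$ and $V'''\in L^1\cap L^\infty$. In particular $\kappa:=\|V''\|_\infty$ is finite. The noise level satisfies
\begin{equation}\label{temp}
0<\theta_N\to0\quad(s\le1),\qquad\theta_N=\theta>0\quad(s>1).
\end{equation}
This includes $\theta_N=a_NN^s/\beta$ for every $\beta>0$. Constants $C$ may depend on the time horizon, but not on $N$ or on the parameter $\eps$ introduced below.

\medskip\noindent{\bf Lagrangian coordinates.}
Let $\HH:=L^2(0,1)$, with scalar product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$, and let $\KK\subset\HH$ be the cone of non-decreasing functions. Quantile functions identify $\KK$ isometrically with the Wasserstein space of probability measures with finite variance. A vector $\la\in\R^N$ is identified with the step function equal to $\la^i$ on $(\frac{i-1}N,\frac iN]$. The interaction term in (\ref{SDE}) is then $-\nabla\cH_N$, where
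$$\cH_N(\la):=\frac{a_N}N\sum_{i<j}g(\la^j-\la^i)$$
is convex on ordered configurations. The initial configurations $\la_0$ are deterministic, have distinct points, and converge in $\HH$ to some $X_0\in\KK$.

Given $h\in C_c^\infty((0,\infty)\times\R)$ and $|\eps|\le1$, put
$$b^\eps(t,x):=-V'(x)+\eps h(t,x).$$
We write $\la^\eps$ for the solution of (\ref{SDE}) with $b^\eps$ in place of $-V'$, with the same noise and initial condition. The index $\eps$ is dropped when $\eps=0$.

These solutions are global and never collide. Indeed, let $d$ be the smallest gap. The total repulsion on the particles to its right is at least $a_Nd^{-1-s}$, so $\|\nabla\cH_N\|^2\ge c_Nd^{-2-2s}$, whereas the second derivatives of $\cH_N$ are $O(d^{-2-s})$. Hence $\cH_N+\|\cdot\|^2$ is a Lyapunov function. This holds for any Lipschitz external drift and any noise level, zero included.

\begin{Definition}[free energy]\label{def:F}
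For $v>0$ let $\sigma(v):=1/v$ if $s=1$, and
$$\sigma(v):=-\lim_{n\to\infty}\frac\theta n\log\int_{0<z_1<\dots<z_n<nv}
e^{-\frac1\theta\sum_{i<j}g(z_j-z_i)}\,dz\qquad\text{if }s>1.$$
The pressure is $P(\rho):=-\sigma'(1/\rho)$, with $P(0):=0$. For $X\in\KK$ let
$$\cF(X):=\frac12\iint g(X(p)-X(p'))\,dp\,dp'\quad(s<1),\qquad
\cF(X):=\int_0^1\sigma(X'(p))\,dp\quad(s\ge1),$$
where $X'$ is the almost everywhere derivative. Outside $\KK$, let $\cF:=+\infty$.
\end{Definition}

The properties of $\sigma$ and $P$ are collected in section \ref{sec:state}. The functional $\cF$ is convex and lower semi-continuous on $\HH$ \cite[\S9.3]{AGS}, and its domain is dense in $\KK$. By the theory of maximal monotone operators \cite[Ch.\ III]{Bre}, there is a unique continuous path $X^\eps$ in $\KK$, issued from $X_0$ and locally Lipschitz for $t>0$, such that
\begin{equation}\label{flow}
\dot X^\eps_t=b^\eps(t,X^\eps_t)-A^\eps_t,\qquad A^\eps_t\in\partial\cF(X^\eps_t),\qquad\text{for a.e. }t.
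\end{equation}
On each interval $[t_0,T]$ with $t_0>0$, one may choose $A_t^\eps\in\partial\cF(X_t^\eps)$ for every $t$, with $\|A^\eps_t\|\le C$. Let $\mu^\eps_t$ be the measure with quantile function $X^\eps_t$, and $M^\eps_t$ its distribution function.

\begin{Proposition}[hydrodynamic limit]\label{prop:LLN}
For every $t\ge0$, $\E\|\la^\eps_t-X^\eps_t\|^2\to0$ as $N\to\infty$. This quantity is bounded uniformly in $N$ on bounded time intervals.
\end{Proposition}

For $s<1$ the Fourier transform of $g$ is $c_s|\omega|^{s-1}$ with $c_s>0$. We let $\alpha:=\frac{1+s}2$ and denote by $\Lambda$ the multiplier $c_s|\omega|^{1+s}$. Its quadratic form, on the Sobolev space $H^\alpha(\R)$, is
\begin{equation}\label{form}
\cE(w_1,w_2)=\frac{1+s}2\iint\frac{(w_1(x)-w_1(y))(w_2(x)-w_2(y))}{|x-y|^{2+s}}\,dx\,dy.
\end{equation}

\begin{Lemma}[the density]\label{lem:density}
Let $0<t_0<T$. For $t\in[t_0,T]$ the measure $\mu^\eps_t$ has a density $\rho^\eps_t\le C$.
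\begin{itemize}
\item[(i)] Let $s<1$ and $u^\eps:=-g'*\rho^\eps$. Then $\int_{t_0}^T\|\rho^\eps_t\|^2_{H^\alpha}dt\le C$, and
\begin{equation}\label{PDE1}
\partial_tM^\eps+(b^\eps+u^\eps)\rho^\eps=0.
\end{equation}
\item[(ii)] Let $s\ge1$. Then $\rho^\eps_t(x)$ is continuous in $(\eps,t,x)$ and tends to $0$ uniformly as $|x|\to\infty$. The functions $\partial_xP(\rho^\eps_t)$ and $\partial_tM^\eps_t$ are bounded in $L^2(\R)$, and
\begin{equation}\label{PDE2}
\partial_tM^\eps+b^\eps\rho^\eps=\partial_xP(\rho^\eps).
\end{equation}
\end{itemize}
\end{Lemma}

Thus $\rho$ solves a fractional porous medium equation for $s<1$, the porous medium equation for $s=1$, and a non-linear diffusion equation for $s>1$. We now introduce the linearizations of these equations.

\begin{Definition}[response]\label{def:response}
A {\em response to $h$} is a function $m_t(x)$ which is continuous in $t$ as a distribution, vanishes for small $t$, satisfies $|m|\le C\rho$ on bounded time intervals, and solves the following equation.
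\begin{itemize}
\item[(i)] For $s<1$: $m\in L^2_{loc}(dt;H^\alpha)$ and, in the weak sense (\ref{weak}) below,
\begin{equation}\label{lin1}
\partial_tm=(V'-u)\partial_xm-\rho\Lambda m+\rho h.
\end{equation}
\item[(ii)] For $s\ge1$: in the open set $\Omega:=\{(t,x):t>0,\ \rho_t(x)>0\}$ one has $\partial_xm\in L^2_{loc}$ and, in the sense of distributions,
\begin{equation}\label{lin2}
\partial_tm=V'\partial_xm+\partial_x(P'(\rho)\partial_xm)+\rho h.
\end{equation}
\end{itemize}
\end{Definition}

\subsection{Main result and outline of the article}

\noindent{\bf Assumptions on $V$.} {\em $V\in C^3$ and $V'''\in L^1\cap L^\infty$. If $s>1$, we also assume that $V''\ne0$ almost everywhere, or else that $P$ is differentiable on $(0,\infty)$.}

\medskip\noindent
Quadratic potentials and their smooth compactly supported perturbations, convex or not, satisfy the first condition. The second one ensures that $P'(\rho_t(x))$ is defined almost everywhere in $\Omega$. We expect $P$ to be smooth, but we only prove that it is locally Lipschitz.

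\medskip\noindent{\bf Assumptions on the initial configuration.} {\em The points $\la^i_0$ are deterministic and distinct. Their empirical measure converges, in quadratic Wasserstein distance, to a probability measure with finite variance.}

\medskip\noindent
The limit may have atoms or holes. There is no condition on the rate of convergence or on the initial energy.

\medskip\noindent{\bf Main Theorem (Gaussian fluctuations).}
{\em Let $s>0$ and assume (\ref{temp}). For $t>0$ and $f\in C^1(\R)$ with bounded derivative, let
$$Y^N_t(f):=\frac1{\sqrt{N\theta_N}}\Big(\sum_{i=1}^Nf(\la^i_t)-\E\sum_{i=1}^Nf(\la^i_t)\Big).$$
\begin{enumerate}
\item Every $h\in C_c^\infty((0,\infty)\times\R)$ has a unique response $m^h$. There is a unique $\eta^{t,f}\in L^2((0,t)\times\R,\rho_r(x)\,dr\,dx)$ such that
\begin{equation}\label{duality}
\int_0^t\!\!\int\eta^{t,f}\,h\,\rho\,dx\,dr=\int f'\,m^h_t\,dx\qquad\text{for all }h.
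\end{equation}
It is non-zero unless $f'=0$ $\mu_t$-almost everywhere.
\item Let $\eta_i(r)$ be the average of $p\mapsto\eta^{t,f}(r,X_r(p))$ over $(\frac{i-1}N,\frac iN]$. Then
\begin{equation}\label{wiener}
\E\Big|Y^N_t(f)-\sqrt{\frac2N}\sum_{i=1}^N\int_0^t\eta_i(r)\,dW^i_r\Big|^2\longrightarrow0.
\end{equation}
\item Consequently the family $(Y^N_t(f))_{t,f}$ converges in finite-dimensional distributions, together with its covariances, to the centered Gaussian process with
\begin{equation}\label{cov}
\E[Y_{t_1}(f_1)Y_{t_2}(f_2)]=2\int_0^{t_1\wedge t_2}\!\!\int\eta^{t_1,f_1}\,\eta^{t_2,f_2}\,\rho\,dx\,dr.
\end{equation}
\end{enumerate}}

At fixed $\beta$, the fluctuations of $\sum_if(\la^i_t)$ therefore have exact order $N^{s/2}$ for $s<1$, $(N/\log N)^{1/2}$ for $s=1$, and $N^{1/2}$ for $s>1$. Formulas (\ref{duality}) and (\ref{cov}) say that $Y=-\partial_xm$, where $m$ is the response obtained by replacing $\rho h$ with $\sqrt{2\rho}\,\Xi$, and $\Xi$ is a space-time white noise. In other words, $Y$ is the solution by transposition, with $Y_0=0$, of the equations of fluctuating hydrodynamics:
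\begin{align*}
\partial_tY&=\partial_x\big((V'+g'*\rho)Y+\rho\,(g'*Y)\big)-\partial_x(\sqrt{2\rho}\,\Xi)&&(s<1),\\
\partial_tY&=\partial_x(V'Y)+\partial_x^2(P'(\rho)Y)-\partial_x(\sqrt{2\rho}\,\Xi)&&(s\ge1).
\end{align*}
We center by the exact mean, which at this precision depends on the microscopic initial data. We do not compute this mean, and we do not prove tightness in path space.

The theorem also gives a static result, valid up to the edge of the support.

\begin{Corollary}[equilibrium]\label{cor}
Assume moreover that $\inf V''>0$, and let $\la$ follow the invariant measure of (\ref{SDE}). For $s$ and $f$ as above, $(N\theta_N)^{-1/2}(\sum_if(\la^i)-\E\sum_if(\la^i))$ converges in law to a centered Gaussian variable. Its variance is $\lim_{t\to\infty}\Var\,Y_t(f)$, where $X_0$ is the minimizer of $\cF(X)+\int_0^1V(X)\,dp$.
\end{Corollary}

\noindent{\em Scheme of proof.} For a suitable class of observables $F$ we prove the pathwise inequality
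$$F(\la^\eps)-F(\la)\ge\eps\int_0^t\langle\eta^N_r,h(r,\la_r)\rangle\,dr-C\eps^2$$
for both signs of $\eps$. As $N\to\infty$, the left-hand side tends to $F(X^\eps)-F(X)$. We show that this function of $\eps$ is differentiable at $0$, which identifies the weak limit of $\eta^N$. Monotonicity of $\eta^N$ turns weak convergence into strong convergence.

\medskip
Section \ref{sec:convex} contains the convexity argument, and section \ref{sec:response} the differentiability of the hydrodynamic flow. The Main Theorem and its corollary are proved in section \ref{sec:gauss}. Proposition \ref{prop:LLN} is proved in section \ref{sec:LLN}, since we need it in greater generality than we could quote. The two appendices deal with the equation of state and with Lemma \ref{lem:density}.

\section{Convexity of the particle flow}\label{sec:convex}

Write $\phi(r):=-g'(r)=r^{-1-s}$ for $r>0$. Apart from the absence of collisions, this section only uses the fact that $\phi$ is decreasing and convex.

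\begin{Lemma}\label{lem:sup}
Almost surely, $\|\la^\eps_t-\la_t\|_\infty\le|\eps|\,e^{\kappa t}\int_0^t\|h(r,\cdot)\|_\infty\,dr$.
\end{Lemma}

\pf The noise cancels in $\Delta:=\la^\eps-\la$. Since $\phi$ is decreasing,
$$\dot\Delta^i=-\sum_jc_{ij}(\Delta^i-\Delta^j)-c_i\Delta^i+\eps h(t,\la^{\eps,i}_t)$$
with $c_{ij}\ge0$ and $|c_i|\le\kappa$. The maximum principle gives the result. \eop

Fix $t>0$. We consider observables of the form
$$F(\la):=\int_0^1f(\la_t)\,dp+\int_0^t\!\!\int_0^1\Psi_r(\la_r)\,dp\,dr,$$
where $f'$ and $\Psi'_r$ are continuous and bounded. The {\em dual solution} of $F$ is the solution $(\eta^N_r)_{r\le t}$ of the linear ordinary differential equation
\begin{equation}\label{dual}
\dot\eta^N_r=L_r\eta^N_r+V''(\la_r)\eta^N_r-\Psi'_r(\la_r),\qquad\eta^N_t=f'(\la_t).
\end{equation}
Here $L_r$ is the Hessian of $\cH_N$ at $\la_r$:
$$(L_r\eta)^i:=a_N\sum_{j\ne i}g''(\la^i_r-\la^j_r)(\eta^i-\eta^j).$$
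The dual solution is linear in $F$. It is not adapted to the Brownian filtration $(\mathcal G_r)$.

\begin{Lemma}\label{lem:CO}
Let $\Psi=0$. Then $\|\eta^N_r\|\le e^{\kappa t}\|f'(\la_t)\|$, and
\begin{equation}\label{CO}
Y^N_t(f)=\sqrt{\frac2N}\sum_{i=1}^N\int_0^t\E[\eta^{N,i}_r\,|\,\mathcal G_r]\,dW^i_r.
\end{equation}
\end{Lemma}

\pf The bound holds because $L_r$ is a non-negative symmetric matrix. By convexity of $\cH_N$ and Gronwall's lemma, $F$ is Lipschitz along Cameron--Martin shifts of $W$. It therefore has a bounded Malliavin derivative \cite{ES}. Almost every trajectory stays at positive distance from collisions on $[0,t]$, so the derivative in a given direction is obtained by linearizing (\ref{SDE}). Equation (\ref{dual}) is the adjoint of the linearized equation. Hence $D^i_rF=\sqrt{2\theta_N}\,N^{-1}\eta^{N,i}_r$, and (\ref{CO}) is the Clark--Ocone formula \cite[\S1.3]{Nua}. \eop

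\begin{Definition}
The observable $F$ is {\em admissible} if $f\in C^2$ is convex and Lipschitz and if, for some $B_0\ge\|f'\|_\infty$,
$$\Psi'_r(x)=B(r)\int_{-\infty}^x|V'''|,\qquad B(r):=B_0\,e^{(\kappa+\|V'''\|_{L^1})(t-r)}.$$
\end{Definition}

If $f'\in C_c^\infty$, then $f$ is a difference of two convex Lipschitz functions of class $C^2$. Taking the same $B_0$ for both, we see that $\int_0^1f(\la_t)\,dp$ is a {\em difference of two admissible observables}.

\begin{Lemma}[monotonicity]\label{lem:mono}
Let $F$ be admissible. For all $r\le t$, $\|\eta^N_r\|_\infty\le B(r)$ and $\eta^{N,1}_r\le\dots\le\eta^{N,N}_r$.
\end{Lemma}

\pf The maximum principle gives
$$\|\eta^N_r\|_\infty\le B_0+\int_r^t\big(\kappa\|\eta^N_{r'}\|_\infty+\|V'''\|_{L^1}B(r')\big)\,dr'.$$
The function $B$ satisfies the corresponding equality, so the first claim follows.

Let $\del^k:=\eta^{N,k+1}-\eta^{N,k}$. Since $L$ annihilates constants, $(L\eta^N)^k-(L\eta^N)^{k+1}$ is a linear form in $\del$. We claim that the coefficient of $\del^l$ is non-negative for $l\ne k$. It is the value of the form at the vector $\eta^i={\bf 1}_{i>l}$, which is non-decreasing and satisfies $\eta^k=\eta^{k+1}$. For such a vector,
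$$(L\eta)^k-(L\eta)^{k+1}=a_N\sum_{j\ne k,k+1}\big(g''(\la^{k+1}-\la^j)-g''(\la^k-\la^j)\big)(\eta^j-\eta^k).$$
Now $g''=-\phi'$ decreases with the distance. So both factors are non-negative for $j>k+1$ and non-positive for $j<k$, which proves the claim.

The other terms of (\ref{dual}) contribute to $-\dot\del^k$ the diagonal term $-V''(\la^{k+1})\del^k$ and the source
$$\int_{\la^k}^{\la^{k+1}}\big(B(r)|V'''(x)|-\eta^{N,k}V'''(x)\big)\,dx\ge0.$$
In reversed time, $\del$ thus solves a linear system whose off-diagonal coefficients, source and initial value are non-negative. Hence $\del\ge0$. \eop

\begin{Proposition}[tangent inequality]\label{prop:tangent}
Let $F$ be admissible. For every $h$ and $|\eps|\le1$, almost surely,
\begin{equation}\label{tangent}
F(\la^\eps)-F(\la)\ge\eps\int_0^t\langle\eta^N_r,h(r,\la_r)\rangle\,dr-C\eps^2.
\end{equation}
\end{Proposition}

\pf Let $\Delta:=\la^\eps-\la$, $d_{ij}:=\la^j-\la^i$ and $\Delta_{ij}:=\Delta^j-\Delta^i$. Both $\Delta$ and $\eta^N$ are $C^1$ in time, so the following computation is pathwise. For any vector $\eta$,
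$$\langle\eta,-\nabla\cH_N(\la)\rangle=\frac{a_N}N\sum_{i<j}(\eta^j-\eta^i)\phi(d_{ij}),\qquad
\langle L\eta,\Delta\rangle=-\frac{a_N}N\sum_{i<j}(\eta^j-\eta^i)\phi'(d_{ij})\Delta_{ij}.$$
By Lemmas \ref{lem:sup} and \ref{lem:mono}, $\|\Delta\|_\infty\le C|\eps|$ and $\|\eta^N\|_\infty\le C$. Expanding $V'$ and $h$, we obtain
$$\frac d{dr}\langle\eta^N_r,\Delta_r\rangle=R_r-\langle\Psi'_r(\la_r),\Delta_r\rangle+\eps\langle\eta^N_r,h(r,\la_r)\rangle+O(\eps^2),$$
where
$$R:=\frac{a_N}N\sum_{i<j}(\eta^{N,j}-\eta^{N,i})\big[\phi(d_{ij}+\Delta_{ij})-\phi(d_{ij})-\phi'(d_{ij})\Delta_{ij}\big].$$
Both $d_{ij}$ and $d_{ij}+\Delta_{ij}$ are positive, so the bracket is non-negative by convexity of $\phi$. By Lemma \ref{lem:mono}, $R\ge0$. Integrating from $0$ to $t$, we find that
$$\langle f'(\la_t),\Delta_t\rangle+\int_0^t\langle\Psi'_r(\la_r),\Delta_r\rangle\,dr$$
is at least the right-hand side of (\ref{tangent}). It is at most the left-hand side, because $f$ and $\Psi_r$ are convex. \eop

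\begin{Lemma}[compactness]\label{lem:compact}
Let $F$ be admissible. There is a deterministic compact subset of $L^2((0,t)\times(0,1))$ which contains $\eta^N$ almost surely, for all $N$.
\end{Lemma}

\pf Let $S(r,p):=\int_p^1\eta^N_r$. By Lemma \ref{lem:mono}, $S$ is concave and uniformly Lipschitz in $p$, and
$$\sum_{j>k}(L\eta^N)^j=a_N\sum_{i\le k<j}g''(d_{ij})(\eta^{N,j}-\eta^{N,i})\ge0.$$
By (\ref{dual}), $r\mapsto S(r,p)+Cr$ is therefore non-decreasing. Helly's theorem shows that any sequence of functions with these properties has a pointwise convergent subsequence. By concavity, the derivatives in $p$ then converge almost everywhere. They are bounded, so they converge in $L^2$. \eop

\section{Linear response of the hydrodynamic equation}\label{sec:response}

\begin{Proposition}\label{prop:response}
Every $h$ has a unique response $m^h$. For every $t>0$ and every Lipschitz function $f$,
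\begin{equation}\label{deriv}
\lim_{\eps\to0}\frac1\eps\Big(\int f\,d\mu^\eps_t-\int f\,d\mu_t\Big)=\int f'\,m^h_t\,dx,
\end{equation}
where the limit is two-sided.
\end{Proposition}

\subsection{Difference quotients}

Choose $t_0>0$ such that $h=0$ for $t\le2t_0$. We work on an interval $[t_0,T]$. Let
$$\xi^\eps:=(X^\eps-X)/\eps,\qquad m^\eps:=(M-M^\eps)/\eps.$$
Both vanish for $t\le2t_0$, and the quotient in (\ref{deriv}) equals $\int f'm^\eps_t\,dx$. Lemma \ref{lem:sup} and Proposition \ref{prop:LLN} give $\|\xi^\eps\|_\infty\le C$, whence
\begin{equation}\label{major}
|m^\eps_t(x)|\le|\eps|^{-1}\mu_t\big([x-C|\eps|,x+C|\eps|]\big).
\end{equation}
The right-hand side is bounded, and converges in $L^1(\R)$ to $2C\rho_t$. So $m^\eps_t$ is weakly relatively compact in $L^1$, and its limit points are bounded by $2C\rho_t$.

It is therefore enough to prove two facts. First, every sequence $\eps\to0$ has a subsequence along which $m^\eps_t$ converges weakly, for all $t$, to a response. Second, responses are unique.

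\subsection{The long-range case $s<1$}

The functions $\rho^\eps$ are bounded in $L^2_tH^\alpha$. We have $\partial_xu^\eps=\Lambda\rho^\eps$, and $u^\eps$ is obtained from $\rho^\eps$ by a multiplier of modulus $c_s|\omega|^s$. Since $\alpha-s=1-\alpha$, it follows that $u^\eps\in L^2_tH^{1-\alpha}$.

\medskip\noindent{\em Step 1: the limit equation.} Put $\bar\rho:=\frac12(\rho+\rho^\eps)$ and $\bar u:=\frac12(u+u^\eps)$. We have $\rho^\eps-\rho=-\eps\partial_xm^\eps$ and $u^\eps-u=-\eps\Lambda m^\eps$. As (\ref{PDE1}) is quadratic, subtraction gives exactly
$$\partial_tm^\eps=(V'-\bar u)\partial_xm^\eps-\bar\rho\Lambda m^\eps+\rho^\eps h.$$
Hence, for $\zeta\in C_c^\infty(\R)$,
$$\frac d{dt}\int\zeta m^\eps=\int m^\eps\big[(\bar u-V')\zeta'-V''\zeta+\zeta\Lambda\bar\rho-\Lambda(\zeta\bar\rho)\big]+\int\zeta\rho^\eps h.$$
The commutator $w\mapsto\zeta\Lambda w-\Lambda(\zeta w)$ maps $H^s$ into $L^2$, with norm at most $C\|\zeta\|_{H^3}$. This is seen on the Fourier side, from
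$$\big||\omega|^{1+s}-|\omega'|^{1+s}\big|\le C(1+|\omega-\omega'|)^{1+s}(1+|\omega'|)^s.$$
Now $\bar\rho-\rho$ tends to $0$ in $L^2_tH^{-1}$ and is bounded in $L^2_tH^\alpha$. Since $s<\alpha$, it tends to $0$ in $L^2_tH^s$. So the bracket converges strongly in $L^2_{t,x}$, and the functions $t\mapsto\int\zeta m^\eps_t$ are equicontinuous. Along a subsequence, $m^\eps_t$ converges weakly for all $t$ to a solution $m$ of
\begin{equation}\label{weak}
\frac d{dt}\int\zeta m=\int m\big[(u-V')\zeta'-V''\zeta+\zeta\Lambda\rho-\Lambda(\zeta\rho)\big]+\int\zeta\rho h.
\end{equation}

\medskip\noindent{\em Step 2: $m\in L^2_tH^\alpha$.} By (\ref{flow}), $\int_{t_0}^T\langle A^\eps-A,X^\eps-X\rangle\,dt\le C\eps^2$. The definition of the subdifferential gives
$$\tfrac12\langle A^\eps-A,X^\eps-X\rangle\ge\cF(X)+\cF(X^\eps)-2\cF\big(\tfrac12(X+X^\eps)\big).$$
For $d,d'>0$ we have $g(d)+g(d')-2g(\frac{d+d'}2)\ge\frac14g''(d\vee d')(d-d')^2$. Therefore, for fixed $\del>0$ and small $\eps$,
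$$\int_{t_0}^T\!\!\iint\frac{(\xi^\eps_t(p)-\xi^\eps_t(p'))^2}{(|X_t(p)-X_t(p')|+\del)^{2+s}}\,dp\,dp'\,dt\le C,$$
with $C$ independent of $\del$. The same bound holds for a weak limit $\xi$ of $\xi^\eps$, and then with $\del=0$.

Since $\int\zeta m^\eps_t\,dx=\langle\zeta(X_t),\xi^\eps_t\rangle+O(\eps)$, we have $m=\rho\tilde\xi$ with $\tilde\xi_t:=\xi_t\circ M_t$. As $\tilde\xi$ is bounded,
$$|m(x)-m(y)|^2\le2\rho(x)\rho(y)|\tilde\xi(x)-\tilde\xi(y)|^2+C|\rho(x)-\rho(y)|^2.$$
Divide by $|x-y|^{2+s}$ and integrate. The first term is finite by the previous bound, and the second by Lemma \ref{lem:density}. So $m$ is a response.

\medskip\noindent{\em Step 3: uniqueness.} We use a commutator argument in the manner of \cite{CET}. Let $w$ be the difference of two responses. It is bounded and belongs to $L^2_tH^\alpha$. Also $V'w\in L^\infty_tL^2$, because $|w|\le C\rho$ and $\rho$ is bounded with finite variance. Thus (\ref{weak}), with $h=0$, extends to $\zeta\in H^3$.

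Let an index $\del$ denote convolution with an even mollifier at scale $\del$, and take $\zeta=(w_\del)_\del$. Then
\begin{equation}\label{moll}
\frac12\frac d{dt}\int w_\del^2=\int(uw)_\del\,\partial_xw_\del-\int(V'w)_\del\,\partial_xw_\del-\int V''w\zeta+\cE(\rho,\zeta w)-\cE(w,\zeta\rho).
\end{equation}
We integrate in time and let $\del\to0$. Since $\alpha<1$, $\del^{1-\alpha}\partial_xw_\del\to0$ in $L^2_{t,x}$. Moreover
$$\|(uw)_\del-u_\del w_\del\|_{L^2}\le C\del^{1-\alpha}\|w\|_\infty\|u\|_{H^{1-\alpha}},\qquad
\|(V'w)_\del-V'w_\del\|_{L^2}\le C\del\|w\|_{L^2}.$$
Up to vanishing errors, the first two terms of (\ref{moll}) are thus $-\frac12\cE(\rho_\del,w_\del^2)$ and $\frac12\int V''w_\del^2$.

The space $H^\alpha\cap L^\infty$ is an algebra. So $w_\del^2$, $\zeta w$ and $\zeta\rho$ are bounded in $L^2_tH^\alpha$, and they converge weakly there to $w^2$, $w^2$ and $w\rho$. As $\rho_\del\to\rho$ strongly, we get
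$$\frac12\frac d{dt}\int w^2=-\frac12\int V''w^2+\frac12\cE(\rho,w^2)-\cE(w,w\rho).$$
By (\ref{form}), the last two terms add up to
$$-\frac{1+s}4\iint(\rho(x)+\rho(y))\frac{(w(x)-w(y))^2}{|x-y|^{2+s}}\,dx\,dy\le0.$$
Gronwall's lemma gives $w=0$.

\subsection{The short-range case $s\ge1$}

On compact subsets of $(0,\infty)$, the difference quotients of $P$ lie between two positive constants (Lemma \ref{lem:state}).

\medskip\noindent{\em Step 1: $P'(\rho)$ is defined almost everywhere in $\Omega$.} This is clear if $P$ is differentiable, and in particular for $s=1$. Otherwise $V''\ne0$ almost everywhere.

The quotient $n:=(M_{t+\tau}-M_t)/\tau$ is locally bounded in $L^2$, uniformly in $\tau$. By (\ref{PDE2}) it solves $\partial_tn=V'\partial_xn+\partial_x(a\,\partial_xn)$, where $a$ is a difference quotient of $P$. This equation is locally uniformly parabolic in $\Omega$. Multiplying by $n$ times a squared cut-off (Caccioppoli's inequality), we bound $\partial_xn$ in $L^2_{loc}(\Omega)$. Hence $\partial_t\rho\in L^2_{loc}(\Omega)$. By Lemma \ref{lem:density}, $\rho\in H^1_{loc}(\Omega)$, and
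\begin{equation}\label{strong}
\partial_x^2P(\rho)=\partial_t\rho-V'\partial_x\rho-V''\rho\in L^2_{loc}(\Omega).
\end{equation}

Let $E\subset\Omega$ be the preimage under $\rho$ of the null set where $P$ is not differentiable. The gradient of a Sobolev function vanishes almost everywhere on the preimage of a null set. So $\partial_t\rho$, $\partial_x\rho$ and $\partial_xP(\rho)$ vanish almost everywhere on $E$. The same fact, applied to $\partial_xP(\rho_t)$ at fixed $t$, shows that $\partial_x^2P(\rho)$ does too. By (\ref{strong}), $V''\rho=0$ almost everywhere on $E$. Hence $E$ is null.

\medskip\noindent{\em Step 2: the limit equation.} By (\ref{PDE2}),
$$\partial_tm^\eps=V'\partial_xm^\eps+\partial_x(a^\eps\partial_xm^\eps)+\rho^\eps h,\qquad
a^\eps:=\frac{P(\rho^\eps)-P(\rho)}{\rho^\eps-\rho},$$
with $a^\eps:=P'(\rho)$ where $\rho^\eps=\rho$. On a compact subset of $\Omega$, $\rho^\e\to\rho$ uniformly. So the coefficients $a^\eps$ stay between two positive constants there, and by Step 1 they converge almost everywhere to $P'(\rho)$.

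As $m^\eps$ is bounded, Caccioppoli's inequality bounds $\partial_xm^\eps$ in $L^2_{loc}(\Omega)$. The equation then gives weak equicontinuity in time, locally in $\Omega$. By (\ref{major}), the mass of $m^\eps_t$ on $\{\rho_t\le\del\}$ is small when $\del$ and $\eps$ are. Along a subsequence, $m^\eps_t$ thus converges weakly for all $t$, and the limit is a response.

\medskip\noindent{\em Step 3: uniqueness.} Let $w$ be the difference of two responses, and let $\del>0$. Since $|w|\le C\rho$, the restriction of $(w-\del)_+$ to $t\le T$ is supported in a compact subset of $\Omega$. It is therefore a legitimate test function, and
$$\frac12\frac d{dt}\int(w-\del)_+^2\le-\frac12\int V''(w-\del)_+^2.$$
So $w\le\del$. Letting $\del\to0$ and replacing $w$ by $-w$, we get $w=0$. This completes the proof of Proposition \ref{prop:response}. \eop

\section{Gaussianity of the fluctuation process}\label{sec:gauss}

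Fix $t>0$ and write $\mathbb L:=L^2((0,t)\times(0,1))$. For $r>0$ the measure $\mu_r$ has no atoms. Hence the map $h\mapsto h(r,X_r(p))$ is an isometry from $L^2(\rho\,dr\,dx)$ onto $\mathbb L$. We identify these two spaces. Test functions $h$ are dense in them.

\medskip\noindent{\em Step 1: admissible observables.} Let $F$ be admissible. Proposition \ref{prop:response} and dominated convergence show that $\eps\mapsto F(X^\eps)$ is differentiable at $0$, with derivative
$$\ell_F(h):=\int f'\,m^h_t\,dx+\int_0^t\!\!\int\Psi'_r\,m^h_r\,dx\,dr.$$
Apply Proposition \ref{prop:tangent} with $\eps>0$ and with $-\eps$:
$$\frac{F(\la)-F(\la^{-\eps})}\eps-C\eps\le\int_0^t\langle\eta^N_r,h(r,\la_r)\rangle\,dr\le\frac{F(\la^\eps)-F(\la)}\eps+C\eps.$$
Let $N\to\infty$, using Proposition \ref{prop:LLN}, and then let $\eps\to0$. Since $\eta^N$ is bounded and $h$ is Lipschitz, we obtain
$$\langle\eta^N,h\rangle_{\mathbb L}\longrightarrow\ell_F(h)\qquad\text{in probability}.$$

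From any subsequence we may extract one along which this holds almost surely for a countable dense family of $h$. By Lemma \ref{lem:compact}, $\eta^N$ then converges almost surely in $\mathbb L$. Its limit $\eta$ is determined by $\langle\eta,h\rangle_{\mathbb L}=\ell_F(h)$, so it is deterministic and does not depend on the subsequence. By boundedness,
\begin{equation}\label{strongeta}
\E\|\eta^N-\eta\|^2_{\mathbb L}\longrightarrow0,\qquad\langle\eta,h\rangle_{\mathbb L}=\ell_F(h)\quad\text{for all }h.
\end{equation}

\medskip\noindent{\em Step 2: general test functions.} Statement (\ref{strongeta}) is linear in $F$. It therefore holds when $\Psi=0$ and $f'\in C_c^\infty$.

For general $f$, choose $f_n'\in C_c^\infty$ converging to $f'$ in $L^2(\mu_t)$. By Lemma \ref{lem:CO} and Proposition \ref{prop:LLN}, the dual solutions of $f$ and $f_n$ satisfy
$$\limsup_{N\to\infty}\E\|\eta^{N,f}-\eta^{N,f_n}\|^2_{\mathbb L}\le C\int|f'-f_n'|^2\,d\mu_t.$$
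Together with $|m^h|\le C\rho$, this extends (\ref{strongeta}) to $f$. The limit is the function $\eta^{t,f}$ of (\ref{duality}).

\medskip\noindent{\em Step 3: the central limit theorem.} By (\ref{CO}) and It\^o's isometry, the left-hand side of (\ref{wiener}) is at most $2\E\|\eta^N-\eta^{t,f}\|^2_{\mathbb L}$. Indeed, conditional expectation and averaging over cells are both contractions. This proves (\ref{wiener}). The Wiener integrals in (\ref{wiener}) are jointly Gaussian, and their covariances converge to (\ref{cov}).

\medskip\noindent{\em Step 4: non-degeneracy.} Suppose that $\eta^{t,f}=0$. Take $h(r,x)=\chi_\del(r)\zeta(x)$, where $\zeta\in C_c^\infty$ and $\chi_\del$ is a smooth probability density supported in $(t-\del,t)$. By Lemma \ref{lem:sup}, $|m^h|\le C\rho$ uniformly in $\del$. Then $m^h_t\to\zeta\rho_t$ weakly as $\del\to0$. This follows from (\ref{weak}) if $s<1$, and from (\ref{lin2}) and Caccioppoli's inequality if $s\ge1$. By (\ref{duality}), $\int f'\zeta\,d\mu_t=0$ for all $\zeta$. The Main Theorem is proved. \eop

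\noindent{\bf Proof of Corollary \ref{cor}.} Let $c:=\inf V''$ and run (\ref{SDE}) from its invariant measure. By Lemma \ref{lem:Laplace} below, $\E\|\la_0-X_0\|^2\to0$. So the Main Theorem applies conditionally on $\la_0$, along almost surely convergent subsequences.

By convexity, the flow contracts Euclidean distances by the factor $e^{-ct}$, and the invariant measure satisfies Poincar\'e's inequality with constant $\theta_N/c$. Hence
$$\Var\Big(\E\Big[\sum_if(\la^i_t)\,\Big|\,\la_0\Big]\Big)\le\frac{N\theta_N}c\,e^{-2ct}\|f'\|_\infty^2.$$
The law of the normalized statistic does not depend on $t$. For every $t$, it is thus within Wasserstein distance $Ce^{-ct}+o(1)$ of the centered Gaussian law with variance $\Var\,Y_t(f)$. Let $N\to\infty$ and then $t\to\infty$. \eop

\section{The hydrodynamic limit}\label{sec:LLN}

We deduce Proposition \ref{prop:LLN} from a statement about Gibbs measures. This is a stochastic version of the principle that convergence of resolvents implies convergence of semigroups \cite{Bre}. The static estimate is of a standard type; compare \cite{HLSS}.

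\subsection{Gibbs measures}

\begin{Lemma}\label{lem:Laplace}
Let $q:\HH\to\R$ be continuous and convex, with $C^{-1}\|y\|^2-C\le q(y)\le C(1+\|y\|^2)$. Let
$$\cZ_N(q):=N^N\int_{y^1<\dots<y^N}e^{-\frac N{\theta_N}(\cH_N+q)(y)}\,dy.$$
Then $-\frac{\theta_N}N\log\cZ_N(q)\to\min(\cF+q)$. If $q$ is strongly convex and $Z$ is the minimizer, then $\E\|y-Z\|^2\to0$ under the corresponding Gibbs measure.
\end{Lemma}

\pf The second claim follows from the first. For small $c>0$, the function $\tilde q:=q-c\|\cdot-Z\|^2$ satisfies the hypotheses, and $\min(\cF+\tilde q)=\min(\cF+q)$. By Jensen's inequality,
$$c\,\E\|y-Z\|^2\le\frac{\theta_N}N\log\frac{\cZ_N(\tilde q)}{\cZ_N(q)}\longrightarrow0.$$
For the first claim we use two facts. Balls of $\KK$ are compact for $L^1$ convergence, by Helly's theorem, and $q$ is lower semi-continuous on them for this convergence. Also $N^N\int_{y^1<\dots<y^N}e^{-cN\|y\|^2}dy\le C^N$.

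\medskip\noindent{\em The case $s<1$.} Since $\theta_N\to0$, the second fact gives
$$-\frac{\theta_N}N\log\cZ_N(q)\ge\inf(\cH_N+q-\theta_N\|\cdot\|^2)-o(1).$$
By compactness and Fatou's lemma, the lower limit of the right-hand side is at least $\min(\cF+q)$.

Conversely, convolve a minimizing measure with a narrow Gaussian. This lowers $\cF$, because $\hat g\ge0$, and produces a density $\varrho$ with finite entropy and quantile function $\tilde Z$. Jensen's inequality with respect to $\varrho^{\otimes N}$ gives $-\frac{\theta_N}N\log\cZ_N(q)\le(\cF+q)(\tilde Z)+o(1)$.

\medskip\noindent{\em The case $s\ge1$: one block.} If $n/N\to w>0$ and $\ell>0$, then
\begin{equation}\label{block}
-\frac{\theta_N}N\log\Big(N^n\int_{0<y^1<\dots<y^n<\ell}e^{-\frac{a_N}{\theta_N}\sum_{i<j}g(y^j-y^i)}dy\Big)\longrightarrow w\,\sigma(\ell/w).
\end{equation}
For $s>1$ this is the definition of $\sigma$. For $s=1$, Jensen's inequality gives
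$$\sum_{i<j}\frac1{y^j-y^i}\ge\sum_{k<n}\frac{(n-k)^2}{k\ell}\sim\frac{n^2\log n}\ell.$$
This is asymptotically an equality when each $y^i$ lies in the first half of the $i$-th of $n$ equal subintervals. The volume factors are $e^{O(N)}$ and $\theta_N\to0$, so (\ref{block}) follows.

\medskip\noindent{\em Lower bound on $\cZ_N$.} Let $Z$ be a minimizer. Put $c_l:=Z(l/K)$ for $0<l<K$, $c_0:=c_1-1$ and $c_K:=c_{K-1}+1$. Divide the particles into $K$ consecutive groups of size $N/K+O(1)$, and confine the $l$-th group to $(c_{l-1}+\del,c_l)$. Different groups contribute at most $Na_Ng(\del)\to0$ to $\cH_N$. Every such configuration is within $o_K(1)$ of $Z$ in $\HH$. By (\ref{block}), after letting $\del\to0$,
$$\limsup_N-\frac{\theta_N}N\log\cZ_N(q)\le\frac1K\sum_{l=1}^K\sigma\big(K(c_l-c_{l-1})\big)+q(Z)+o_K(1).$$
The function $\sigma$ is convex and decreasing, and $\sigma(K)/K\to0$. So the first term on the right is at most $\cF(Z)+o_K(1)$.

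\medskip\noindent{\em Upper bound on $\cZ_N$.} As $\cH_N\ge0$, configurations outside a large ball of $\HH$ are negligible. By compactness it suffices to prove the following. Given $Z$ in the ball and $\gamma<(\cF+q)(Z)$, some $L^1$-neighbourhood of $Z$ in the ball contributes at most $e^{-\gamma N/\theta_N}$ for large $N$.

Divide $(0,1)$ into cells with lengths between $1/2K$ and $2/K$, whose endpoints are continuity points of $Z$. On a small neighbourhood of $Z$, $q$ is at least $q(Z)-o(1)$, and by monotonicity $y$ is close to $Z$ at these endpoints. Discard the interactions between different cells and within the two extreme cells. The extreme cells then contribute a volume of at most $e^{CN\log K/K}$, and each of the other cells is estimated by (\ref{block}). The resulting rate is at least $\cF(Z^K)+q(Z)-o_K(1)$. Here $Z^K$ is the piecewise linear interpolation of $Z$, with slope one on the extreme cells. Since $Z^K\to Z$ in $\HH$ and $\cF$ is lower semi-continuous, the rate exceeds $\gamma$ for large $K$. \eop

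\subsection{Proof of Proposition \ref{prop:LLN}}

We omit the index $\eps$, and let $\kappa'$ be a Lipschitz constant of $b$ in $x$. Put
$$e_N(t,Z):=\E\|\la_t-Z\|^2,\qquad\bar\la_t:=\E\la_t.$$

Let $A\in\partial\cF(Z)$. Then $Z$ minimizes $\cF+q$ for $q(y):=\frac12\|y-Z-A\|^2$. Let $y_t$ be the stationary solution of
$$dy=(-\nabla\cH_N(y)+k-y)\,dt+\sqrt{2\theta_N}\,dW,$$
where $k$ is the projection of $Z+A$ on step functions and $W$ is the noise of (\ref{SDE}). The law of $y_t$ is the Gibbs measure of $q$, so $\E\|y_t-Z\|^2\to0$ by Lemma \ref{lem:Laplace}. By convexity of $\cH_N$,
$$\frac d{dt}\|\la-y\|^2\le2\langle\la-y,b(t,\la)-A+y-Z\rangle.$$
Gronwall's lemma bounds $\E\|\la_t\|^2$. We may then replace $y$ by $Z$, and obtain, uniformly in $0\le t\le t'\le T$,
\begin{equation}\label{integral}
e_N(t',Z)\le e_N(t,Z)+2\int_t^{t'}\big[\langle\bar\la_r-Z,b(r,Z)-A\rangle+\kappa'e_N(r,Z)\big]dr+o(1).
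\end{equation}

We conclude with B\'enilan's uniqueness argument for integral solutions \cite{Bnl}. Along a subsequence, $\bar\la$ and $\E\|\la\|^2$ have weak-$*$ limits $\bar X$ and $Q$ in $L^\infty(dt)$. The corresponding limit of $e_N$ is
$$e(t,Z):=Q(t)-2\langle\bar X_t,Z\rangle+\|Z\|^2\ge0.$$
Let $e^\del$ and $\bar X^\del$ be smooth averages of $e$ and $\bar X$ over $[t,t+\del]$. By (\ref{integral}), for all $t$ and all $A\in\partial\cF(Z)$,
$$\partial_te^\del(t,Z)\le2\langle\bar X^\del_t-Z,b(t,Z)-A\rangle+2\kappa'e^\del(t,Z)+C\del(1+\|Z\|).$$
Take $(Z,A)=(X_t,A_t)$. The gradient of $e^\del$ in $Z$ is $-2(\bar X^\del_t-Z)$, so by (\ref{flow}) the scalar products cancel in the total derivative:
$$\frac d{dt}e^\del(t,X_t)\le2\kappa'e^\del(t,X_t)+C\del.$$
The domain of $\partial\cF$ is dense in $\KK$. Applying (\ref{integral}) at $t=0$ with $Z$ close to $X_0$ gives $e^\del(0,X_0)\to0$ as $\del\to0$. Hence $e(t,X_t)=0$ for almost every $t$. In other words, $\int_0^Te_N(t,X_t)\,dt\to0$.

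Finally, fix $t>0$. By (\ref{integral}), $e_N(t,X_t)\le e_N(r,X_t)+C(t-r)+o(1)$ for $r<t$. Averaging over $r\in[t-\del,t]$ and letting $\del\to0$ proves that $e_N(t,X_t)\to0$. \eop

\section{Appendix. The equation of state}\label{sec:state}

For $s=1$, $P(\rho)=\rho^2$. For $s>1$ the potential $g$ is stable and tempered. So the limit in Definition \ref{def:F} exists, is finite, and is continuous in $v$. It is unchanged if the length $nv$ is replaced by $nv+o(n)$ \cite[\S3.4]{Rue}.

\begin{Lemma}\label{lem:state}
Let $s>1$. Then $\sigma(v)=-\theta\log v+\psi(v^{-s})$, where $\psi\ge-\theta$ is concave and non-decreasing, and $v\mapsto\psi(v^{-s})$ is convex. The pressure is continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$, with $P'\ge\theta$.
\end{Lemma}

\pf By scaling, the formula holds with
$$\psi(\gamma):=-\lim_{n\to\infty}\frac\theta n\log\int_{0<z_1<\dots<z_n<n}e^{-\frac\gamma\theta\sum_{i<j}g(z_j-z_i)}\,dz.$$
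This function is non-decreasing and at least $-\theta$. It is concave by H\"older's inequality. The map $(v,d)\mapsto(vd)^{-s}$ is jointly convex on $(0,\infty)^2$, so $\pi(v):=\psi(v^{-s})$ is convex by Pr\'ekopa's theorem.

Concavity of $\psi$ means that $v^{s+1}\pi'(v)$ is non-increasing. Thus
$$0\le\pi''\le(s+1)|\pi'|/v$$
in the sense of distributions. So $\sigma'$ is locally Lipschitz, and $P'(1/v)=v^2\sigma''(v)\ge\theta$. Concavity also gives
\begin{equation}\label{virial}
v|\sigma'(v)|\le\theta+s\big(\psi(v^{-s})+\theta\big),
\end{equation}
whence $P(\rho)=O(\rho)$ as $\rho\to0$. \eop

\section{Appendix. Regularity of the density}

We prove Lemma \ref{lem:density}. All bounds are uniform in $|\eps|\le1$. We omit the index $\eps$, and $\kappa'$ is again a Lipschitz constant of $b$.

For $\zeta\in C_c^\infty(\R)$ and small $\tau$, the function $X_t+\tau\zeta(X_t)$ belongs to $\KK$. Differentiating $\cF$ at $\tau=0$ gives
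\begin{equation}\label{variation}
\langle A_t,\zeta(X_t)\rangle=
\begin{cases}
\frac12\iint g'(x-y)(\zeta(x)-\zeta(y))\,d\mu_t(x)\,d\mu_t(y)&(s<1),\\[2pt]
-\int P(\rho_t)\,\zeta'\,dx&(s\ge1).
\end{cases}
\end{equation}
In the second case $\mu_t$ has a density, because $\sigma(0+)=\infty$ forces $X'_t>0$ almost everywhere. For $s>1$, the differentiation is justified by (\ref{virial}) and the concavity of $\psi$. For $s\ge1$ we also have $P(\rho_t)\in L^1$, since $\cF(X_t)<\infty$. Once the bounds below are known, (\ref{flow}) and (\ref{variation}) give (\ref{PDE1}) and (\ref{PDE2}).

\medskip\noindent{\bf The case $s\ge1$.} By (\ref{variation}), $\partial_xP(\rho_t)=\rho_t\,A_t\circ M_t$. Its $L^1$ norm is at most $\|A_t\|\le C$, so $P(\rho_t)$ and $\rho_t$ are bounded. Then $\partial_xP(\rho_t)$ and $\partial_tM_t=-\rho_t\,\dot X_t\circ M_t$ are bounded in $L^2$. In particular the densities are uniformly equicontinuous in $x$. They have bounded second moments and depend weakly continuously on $(\eps,t)$. This proves (ii).

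\medskip\noindent{\bf The case $s<1$: boundedness.} For $b=0$ this smoothing effect is due to \cite{CSV}. Consider the particle system without noise. For fixed $N$ it is the limit of the noisy system as the noise tends to $0$. Since Proposition \ref{prop:LLN} holds for every sequence $\theta_N\to0$, the noiseless system also converges to $X$.

Let $\del=\la^{k+1}-\la^k$ be its smallest gap. The function $r\mapsto\phi(r+\del)-\phi(r)$ is increasing, and $\la^j-\la^i\ge(j-i)\del$. The forces therefore telescope:
\begin{align*}
\dot\del&\ge\frac1N\Big[2\phi(\del)+\Big(\sum_{l=1}^{k-1}+\sum_{l=1}^{N-k-1}\Big)\big(\phi((l+1)\del)-\phi(l\del)\big)\Big]-\kappa'\del\\
&\ge\frac1N\phi(N\del)-\kappa'\del.
\end{align*}
So $J:=N\del$ satisfies $\dot J\ge J^{-1-s}-\kappa'J$, and $J\ge ct^{1/(2+s)}$ for $t\le T$. In the limit, $\rho_t\le Ct^{-1/(2+s)}$.

\medskip\noindent{\bf The case $s<1$: Sobolev regularity.} We use the flow interchange argument of \cite{MMS,LMS}. Let $\cS(X):=-\int_0^1\log X'\,dp=\int\rho\log\rho$ be the entropy. It is finite at time $t_0$ by the previous step, and it is bounded below on balls of $\KK$. Starting from $Z_0:=X_{t_0}$, define
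$$\tilde Z_n:=Z_n+\del\,b(t_0+n\del,Z_n),\qquad
Z_{n+1}:=\mathrm{argmin}\Big(\cF+\frac1{2\del}\|\cdot-\tilde Z_n\|^2\Big).$$
This scheme converges to $X$ as $\del\to0$. Indeed, the scheme with the prescribed force $b(t,X_t)$ converges \cite{CE}, and the two are compared by Gronwall's lemma, since the resolvent is a contraction. Also $\cS(\tilde Z_n)\le\cS(Z_n)+C\del$ for small $\del$.

Let $G_\tau$ be the heat flow, acting on quantile functions. It is the gradient flow of $\cS$, and so satisfies \cite[Ch.\ 11]{AGS}
$$\tfrac12\|G_\tau Z-\tilde Z\|^2-\tfrac12\|Z-\tilde Z\|^2\le\tau\big(\cS(\tilde Z)-\cS(G_\tau Z)\big).$$
By minimality of $Z_{n+1}$,
$$\del\,\frac{\cF(Z_{n+1})-\cF(G_\tau Z_{n+1})}\tau\le\cS(\tilde Z_n)-\cS(G_\tau Z_{n+1}).$$
Let $\rho_{n+1}$ be the density of $Z_{n+1}$. By Plancherel's formula, the quotient on the left increases to $\cE(\rho_{n+1},\rho_{n+1})$ as $\tau\downarrow0$. As $\cS$ is lower semi-continuous,
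$$\del\,\cE(\rho_{n+1},\rho_{n+1})\le\cS(Z_n)-\cS(Z_{n+1})+C\del.$$
Summing over $n$ and using Fatou's lemma gives $\int_{t_0}^T\cE(\rho_t,\rho_t)\,dt\le C$. Since $\rho_t$ is bounded in $L^2$, this proves (i). \eop

\end{document}
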